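\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\ham}{\operatorname{ham}}
\newcommand{\fac}{\operatorname{fac}}
\title{Counting Hamilton cycles in expanders of every degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Fix any $d\ge3$. We prove that every sufficiently large $d$-regular graph or directed graph with a constant spectral gap and logarithmic girth is Hamiltonian. Moreover, its number of Hamilton cycles agrees with its number of cycle factors up to a factor $\exp(n^{1-c})$. In the directed case this number is $\big((1+o(1))(d-1)^{d-1}/d^{d-2}\big)^n$. Earlier criteria based on expansion need the degree to be large. Ours applies to cubic graphs, such as Morgenstern's Ramanujan graphs, and to Cayley graphs of $\mathrm{SL}_2(\mathbb F_p)$ with just two generators.
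\end{abstract}

\section{Introduction}

A \emph{Hamilton cycle} is a cycle containing all the vertices of a graph; in a digraph it must respect the directions of the edges. A \emph{factor} is a collection of disjoint cycles, again directed in a digraph, that cover the vertex set. Factors are governed by matching theory and are well understood. A basic problem is to decide when a sparse graph that has many factors must also have many Hamilton cycles.

For random graphs the answer is known in considerable detail. Frieze \cite{Fri} showed that the random digraph process is typically Hamiltonian once all in- and out-degrees are positive. Ferber, Kwan and Sudakov \cite{FKS}, following Glebov and Krivelevich \cite{GK} in the undirected case, determined the number of Hamilton cycles at that moment up to a factor $(1+o(1))^n$. They count factors, and show that most of them are close to Hamilton cycles. In the regular case, degree three is already enough: almost all $d$-regular graphs \cite{RW} and digraphs \cite{CFM} are Hamiltonian for each $d\ge3$. All these proofs depend on the randomness of the graph, through symmetry, fresh random edges or second moment calculations.

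It is natural to ask which deterministic properties are responsible. For a $d$-regular graph or digraph $G$, let $\lambda(G)$ be the second largest singular value of its adjacency matrix. Krivelevich and Sudakov \cite{KS} proved that a graph is Hamiltonian if $d/\lambda$ is at least about $\log n$, and Krivelevich \cite{Kri} counted Hamilton cycles under a similar condition. Dragani\'c, Montgomery, Munh\'a Correia, Pokrovskiy and Sudakov \cite{DMMPS} then proved the Krivelevich--Sudakov conjecture that a large constant ratio suffices. Recent papers of Brada\v c and Janzer \cite{BJ} and M\"uyesser \cite{Mu} weaken the expansion hypothesis for graphs of large degree.

None of this reaches small degrees, where there is a concrete obstacle: in a cubic graph, P\'osa rotations do not branch. A conjecture attributed to Thomassen says that cubic graphs of large cyclic edge-connectivity are Hamiltonian, and Jaeger and Swart \cite{JS} conjectured the weaker statement that they are 3-edge-colourable. Expanders of large girth are a natural test case for both.

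We show that a spectral gap and logarithmic girth suffice at every degree $d\ge 3$, and that they also determine the number of Hamilton cycles. The girth of a digraph will mean that of its underlying multigraph. Write $\ham(G)$ and $\fac(G)$ for the numbers of Hamilton cycles and of factors.

\begin{thm}\label{thm:main}
For all $d\ge3$ and $\gamma,\varepsilon>0$ there are $c>0$ and $n_0$ such that the following holds. Let $G$ be a $d$-regular graph or digraph on $n\ge n_0$ vertices, with $\lambda(G)\le(1-\gamma)d$ and girth at least $\varepsilon\log n$. Then $G$ is Hamiltonian, and
\[
\ham(G)\ge\exp(-n^{1-c})\fac(G).
\]
\end{thm}

\begin{thm}\label{thm:count}
Fix $d\ge3$ and $\gamma,\varepsilon>0$. Every digraph as in Theorem~\ref{thm:main} has
\[
\left((1+o(1))\frac{(d-1)^{d-1}}{d^{d-2}}\right)^n
\]
directed Hamilton cycles.
\end{thm}

This is the same growth rate as for the expected number of Hamilton cycles in a random $d$-regular digraph. We are not aware of an earlier result deriving Hamiltonicity from expansion and girth at degree three, either for graphs or for digraphs. Theorem~\ref{thm:main} applies to all large non-bipartite Ramanujan graphs of any fixed degree in the families of Lubotzky, Phillips and Sarnak \cite{LPS} and Morgenstern \cite{Mor}, including Morgenstern's cubic graphs. It also gives cases of Lov\'asz's problem on Hamilton cycles in vertex-transitive graphs.

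\begin{cor}\label{cor:SL}
Let $a_1,\dots,a_t\in\mathrm{SL}_2(\mathbb Z)$ freely generate a free group, and let $p$ be a sufficiently large prime. If $t\ge2$, the Cayley graph of $\mathrm{SL}_2(\mathbb F_p)$ with generators $a_1^{\pm1},\dots,a_t^{\pm1}$ is Hamiltonian. If $t\ge3$, so is the Cayley digraph with generators $a_1,\dots,a_t$.
\end{cor}

Our hypotheses exclude bipartite graphs. They also exclude typical random regular graphs, which have a few short cycles, so the results of \cite{CFM,RW} are not special cases of ours.

\subsection{Notation}

A digraph is $d$-regular if all in- and out-degrees are $d$. We treat graphs and digraphs together. Paths, walks and distances refer to the underlying graph, and $B_h(v)$ is the subgraph induced by the vertices within distance $h$ of $v$. A \emph{route} is a path, which is required to be directed if $G$ is a digraph.

In a digraph each vertex has two \emph{ports}, one carrying its outgoing edges and one its incoming edges. In a graph each vertex is a single port. Thus every port meets $d$ edges, and the factors are the edge sets that meet every port exactly $k$ times, where $k=1$ for digraphs and $k=2$ for graphs. Put $b=d-k+1\ge2$; this is the number of ways to extend a route by one edge. A walk is \emph{$M$-alternating} if consecutive edges share a port and lie alternately inside and outside $M$. Taking the symmetric difference of a factor $M$ with a closed $M$-alternating trail gives another factor. We call this \emph{switching}.

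Asymptotics are as $n\to\infty$, and implied constants may depend on $d,\gamma,\varepsilon$. We write a.a.s.\ for ``with probability $1-o(1)$''. A quantity is \emph{negligible} if it is $(\log n)^{-\omega(1)}$.

\section{Proof outline and ingredients}

Let $G$ be as in Theorem~\ref{thm:main}, with $n$ large. As in \cite{FKS,GK}, we turn factors into Hamilton cycles by changing few edges. Since $G$ is fixed, the randomness has to come from the factor.

We first build a sparse \emph{skeleton} $W$, which can merge all the cycles of a factor provided that each of them meets $W$. Its gadgets are of the kind used for sorting networks in \cite{HMMP,KLOP}. We then take a uniformly random factor containing $W$. The key point is that following a cycle of this factor is almost the same as running a random walk on $G$, even after conditioning on what has been seen so far. We prove this by switching along alternating cycles of logarithmic length, whose weighted number can be computed precisely for \emph{every} factor. (Long switchings were used by Gao, Isaev and McKay \cite{GIM} to estimate edge probabilities in random regular subgraphs.) It follows that the cycles missing $W$ are short and rare. We remove them all at once, using the local lemma.

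Put $\Delta=2d$ and $g=\lfloor\varepsilon\log n\rfloor$. Decreasing $\varepsilon$, assume that $\Delta^g\le n^{1/4}$. Define
\[
s=\lceil(\log\log n)^2\rceil,\quad \rho=\lceil\sqrt{\log n}\rceil,\quad r=\Big\lfloor\frac{g}{100\log_2\Delta}\Big\rfloor,\quad \ell=\lfloor2^{r/8}\rfloor,\quad m=\lceil n/\sqrt\ell\rceil .
\]
So $2^{-\Omega(s)}$ is negligible, $s^2=o(\rho)$, $\Delta^\rho=n^{o(1)}$, $\Delta^r\le2^{g/100}$ and $\ell=n^{\Omega(1)}$. Balls of radius at most $g/3$ are trees. Between two given vertices there is at most one non-backtracking walk of length less than $g/2$.

A subgraph $F$ is \emph{$K$-tame} if $F\cap B_\rho(v)$ has at most $K$ components for every vertex $v$. It is \emph{tame} if it is $K$-tame for some $K=O(1)$. A union of boundedly many tame subgraphs is tame, and so is a subpath of a tame path. In a tree, a subtree sharing at most one vertex with a path is within distance $h$ of at most $2h+1$ vertices of that path. This gives the following fact.
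\begin{itemize}
\item[(T)] Let $F$ be tame and $1\le h\le\rho/3$. If a path of length at most $\rho$ has at most one vertex in $F$, then only $O(h)$ of its vertices are within distance $h$ of $F$.
\end{itemize}

Here are the four steps of the proof.

\begin{lem}\label{lem:skeleton}
There is a $1$-tame subgraph $W^+$ of $G$ with $O(m\log^2n)$ edges, and a spanning subgraph $W$ of $W^+$, with the following properties.
\begin{enumerate}
\item[(1)] $W$ is a disjoint union of one cycle (directed, if $G$ is a digraph) and $m$ routes, called \emph{strands}. For the first vertex $x$ of each strand, called its \emph{entrance}, $W^+\cap B_\rho(x)$ is an initial part of the strand.
\item[(2)] Both ends of every edge of $W^+\setminus W$ have degree two in $W$.
\item[(3)] If $M\supseteq W$ is a factor whose cycles all meet $W$, then $M$ differs from a Hamilton cycle in $O(m\log n)$ edges.
\end{enumerate}
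\end{lem}

\begin{lem}\label{lem:extend}
Every factor differs in $O(m\log^3n)$ edges from a factor containing $W$.
\end{lem}

The \emph{pieces} of a factor $M\supseteq W$ are the components of $M-V(W)$. A piece is either a path, both of whose ends are joined to $W$ by edges of $M$, or a cycle, which we call \emph{stray}. If a piece $P$ is stray, or if $P\cap B_r(v)$ is disconnected, we call the components of $P\cap B_r(v)$ \emph{special paths at $v$}. Say that $M$ is \emph{$K$-good} if, for every vertex $v$:
\begin{enumerate}
\item[(G1)] every piece has at most $\ell$ vertices;
\item[(G2)] there are at most $K$ special paths at $v$;
\item[(G3)] at most $K$ stray cycles lie within distance $r$ of some piece that meets $B_r(v)$.
\end{enumerate}

\begin{lem}\label{lem:good}
There is $K=O(1)$ such that a uniformly random factor containing $W$ is a.a.s.\ $K$-good.
\end{lem}

\begin{lem}\label{lem:repair}
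Let $K=O(1)$. Every $K$-good factor differs in $O(2^{-r}n\log n)$ edges from a factor which contains $W$ and has no stray cycle.
\end{lem}

We will use the following standard form of the local lemma (see \cite[Chapter~5]{AS}).

\begin{lem}\label{lem:LLL}
Consider finitely many events, each determined by some members of a family of independent random variables. Suppose that, for each event, the events sharing a variable with it (itself included) have total probability at most $1/4$. Then with positive probability none of the events occurs.
\end{lem}

Our other tool is a set of three non-backtracking random walks. Each starts by traversing a prescribed edge in a prescribed direction.
\begin{itemize}
\item The \emph{route walk} picks uniformly one of the $b$ edges that would extend a route.
\item The \emph{zigzag walk} picks uniformly one of the other $d-1$ edges at the port where it arrived. (For graphs, this is the route walk.)
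\item Given a factor $M$, the \emph{alternating walk} picks uniformly one of the edges at that port that keep it $M$-alternating.
\end{itemize}
The \emph{state} is the last edge traversed, with its direction. After an even number of steps, the state lies in the \emph{class} $\Omega$ of the first edge. For the first two walks $|\Omega|=dn$. For the alternating walk $|\Omega|$ is $kn$ or $(d-k)n$, according as the first edge is in $M$ or not. (In a digraph, the edges of a class are either all traversed forwards or all traversed backwards.)

For each kind of walk, all outcomes of a given even length have the same probability. So the uniform measure on $\Omega$ is stationary, and the time reversal is a walk of the same kind, run backwards. Any two consecutive steps offer at least two choices. Hence:
\begin{itemize}
\item[(B)] Given the past, a prescribed sequence of $u$ steps has probability at most $2^{1-u/2}$. If $u<g/2$, the same bound holds for being at a prescribed vertex $u$ steps later.
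\end{itemize}

The spectral gap enters through the next lemma, proved in the appendix.

\begin{lem}\label{lem:mix}
There are a multiple $T$ of $4$ with $4g\le T=O(\log n)$, and an even random integer $\Lambda\in[T/4,T]$, depending only on $n,d,\gamma,\varepsilon$, with the following property. After $T$ steps of the route or zigzag walk, or $\Lambda$ steps of the alternating walk for any factor, the state equals each element of $\Omega$ with probability $(1\pm1/n)/|\Omega|$.
\end{lem}

Call such a run of steps a \emph{stage}. For $f,f'\in\Omega$, a \emph{bridge from $f$ to $f'$} is a walk of three stages (with independent lengths) that starts with $f$ and is conditioned to end with $f'$. Summing over the outcomes of any one stage gives:
\begin{itemize}
\item[(D)] Up to a factor $1+O(1/n)$ in the probability of each outcome, the first two stages of a bridge form an unconditioned walk from $f$, the last two form an unconditioned walk run backwards from $f'$, and the first and last form an independent pair of such walks.
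\end{itemize}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:count}}

We first deduce the results from Lemmas~\ref{lem:skeleton}--\ref{lem:repair}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A regular digraph has a factor by K\H onig's theorem. A connected bridgeless regular graph of degree at least two has a factor by the theorems of Petersen \cite{Pet} and B\"abler \cite{Bab}. Our graph is connected and has no cut edge: by the girth each side of such an edge would have $n^{\Omega(1)}$ vertices, contradicting the spectral gap. So $\fac(G)>0$.

Choose $c>0$ small enough that each of the changes in Lemmas~\ref{lem:skeleton}(3), \ref{lem:extend} and \ref{lem:repair} involves at most $n^{1-2c}$ edges. At most $N=(dn+1)^{2n^{1-2c}}$ edge sets differ from a given one in at most $2n^{1-2c}$ edges. By Lemma~\ref{lem:extend}, at least $\fac(G)/N$ factors contain $W$. By Lemma~\ref{lem:good}, at least half of these are $K$-good. By Lemmas~\ref{lem:repair} and \ref{lem:skeleton}(3), each of those is within $2n^{1-2c}$ edges of a Hamilton cycle. Thus $\ham(G)\ge\fac(G)/(2N^2)\ge\exp(-n^{1-c})\fac(G)$.
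\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
The factors of $G$ are the perfect matchings of the $d$-regular bipartite graph on its ports, which has $n$ vertices on each side and girth at least $g$. For such bipartite graphs with girth tending to infinity, the number of perfect matchings is $\big((1+o(1))(d-1)^{d-1}/d^{d-2}\big)^n$. The lower bound is due to Schrijver \cite{Sch} and the upper bound to Ab\'ert, Csikv\'ari, Frenkel and Kun \cite{ACFK}. Now use Theorem~\ref{thm:main} and $\ham(G)\le\fac(G)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:SL}]
A reduced word of length $j$ in the generators has entries of size $e^{O(j)}$, so the girth is $\Omega(\log p)$, as observed by Margulis \cite{Mar}. Let $A$ be the adjacency matrix. Then $d^2I-AA^{\mathsf T}$ is the Laplacian of the Cayley multigraph given by the quotients of pairs of generators. These quotients include two elements that freely generate a free group: $a_1^2,a_2^2$ for the graph, and $a_1a_2^{-1},a_1a_3^{-1}$ for the digraph. By the theorem of Bourgain and Gamburd \cite{BG}, the Cayley graphs of $\mathrm{SL}_2(\mathbb F_p)$ on two such elements have a spectral gap bounded away from zero for large $p$. So Theorem~\ref{thm:main} applies.
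\end{proof}

\subsection{Bridges}

A \emph{position} on a walk is an occurrence of a vertex. It is \emph{$u$-deep} if it is at least $u$ steps from both ends.

\begin{lem}\label{lem:deep}
Let $u\le g/3$ and $h\ge0$, and consider any bridge.
\begin{enumerate}
\item[(1)] The probability that some $u$-deep position is within distance $h$ of a given vertex is $O(T\Delta^h2^{-u/2})$.
\item[(2)] The probability that two positions at least $u$ steps apart, one of them $u$-deep, are within distance $h$ of each other is $O(T^2\Delta^h2^{-u/2})$.
\end{enumerate}
\end{lem}

\begin{proof}
The positions concerned lie in at most two stages, so by (D) we may use unconditioned walks. Part (1) follows from (B). In (2), if both positions are on the same walk, apply (B) to the later one. Otherwise condition on the walk containing the other position, and apply (B) to the $u$-deep one.
\end{proof}

\begin{lem}\label{lem:clear}
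Let $F$ be tame, $0\le h\le3s$ and $R=(h+1)s$. Let $\Gamma$ be a bridge from $f$ to $f'$, where $f,f'$ are distinct edges outside $F$, the edge $f$ starts at $x\in V(F)$, and $f'$ ends at $x'\in V(F)$. Suppose that $F\cap B_R(x)$ and $F\cap B_R(x')$ are connected. Then, except with negligible probability:
\begin{enumerate}
\item[(1)] every $(h+1)$-deep position is at distance more than $h$ from $F$;
\item[(2)] $\Gamma$ repeats no vertex, except that possibly $x=x'$;
\item[(3)] if $x,x'$ are at distance more than $g$, then $\Gamma$ is $1$-tame.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), by (D) and symmetry it suffices to consider an unconditioned walk from $x$ with $O(T)$ steps. Let $t>h$ be the first time after $h$ at which it is within distance $h$ of $F$. Note that a non-backtracking walk in a tree, when it first comes within distance $h$ of a subtree, has been following the shortest path to that subtree.

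Suppose $t\le\rho/2$. The walk is at distance $t$ from the component of $F\cap B_\rho(x)$ containing $x$, so it has approached another component. These are all at distance more than $R$ from $x$, and $R-h\ge\max(s,h)$. So the first $s$ steps form one of $O(1)$ prescribed sequences. This has negligible probability by (B).

Suppose $t>\rho/2$, and let $y$ be the position $\lfloor\rho/4\rfloor$ steps earlier. It is at distance more than $h$ from $F$, and since then the walk has followed the shortest path to one of the $O(1)$ components of $F\cap B_\rho(y)$. By (B), this has probability $O(2^{-\rho/8})$ for each $t$.

For (2), two occurrences of a vertex are at least $g$ steps apart. By Lemma~\ref{lem:deep}(2), we may assume that neither is $\lceil s/4\rceil$-deep, so they are near opposite ends. Then $x'\in B_R(x)$, and the shortest path from $x'$ to $x$ lies in $F$. Joining the two short end parts of $\Gamma$ by this path gives a non-backtracking walk of length less than $g$. It can return to its starting vertex only if it is trivial.

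For (3), two positions in different components of $\Gamma\cap B_\rho(v)$ are within distance $2\rho$, but at least $g/2$ steps apart. As $x,x'$ are far apart, one of them is $\lfloor g/3\rfloor$-deep. Apply Lemma~\ref{lem:deep}(2).
\end{proof}

\subsection{The skeleton}

\begin{proof}[Proof of Lemma~\ref{lem:skeleton}]
Let $L=3T/2$, which is even. We first describe an abstract pattern, made of $m$ gadgets indexed by $\mathbb Z_m$. A gadget has a \emph{core cycle} $q_1p_1q_2p_2\dots q_Lp_L$, with edges $p_iq_i$ and $p_iq_{i+1}$ for $i\in\mathbb Z_L$. In the directed case these all point from $p_i$. For $2\le i<L$ there is a \emph{link} from $q_i$ to $p_{i+1}$, which is a route of length $3T+1$. One more link runs from $q_L$ to the vertex $p_2$ of the next gadget. Finally there are two \emph{tails}, routes of length $\rho$, one ending at $p_1$ and one starting at $q_1$.

We will take $W^+$ to be a copy of this pattern, and obtain $W$ by deleting all the edges $p_iq_{i+1}$. Then each gadget has one strand, consisting of $p_1q_1$ and the tails, and everything else forms a single cycle. If $W^+$ is $1$-tame, (1) and (2) are clear.

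For (3), observe that $W$ crosses a gadget along two routes, from $p_1$ to $q_1$ and from $p_2$ to $q_L$. Since $L$ is even, switching on the core cycle replaces them by the routes
\[
p_1q_2\dots p_3q_4\dots p_{L-1}q_L\qquad\text{and}\qquad p_2q_3\dots p_4q_5\dots p_Lq_1,
\]
which cover the same vertices. If the two original routes were on different cycles, these cycles are merged. Every cycle of $M$ other than the cycle of $W$ contains a strand. Choosing one strand on each and switching the corresponding gadgets in turn produces a Hamilton cycle.

It remains to embed the pattern. Map each core cycle independently to a zigzag bridge from a uniformly random state to itself. Given these, map each link independently to a route bridge, with first and last edges chosen uniformly from the suitable edges other than the two adjacent core edges. Map the tails to unconditioned route walks in the same manner. At each vertex of the pattern, the incident edges have distinct images. So vertices at distance less than $g/2$ in the pattern have images at exactly the same distance.

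Call two vertices of the pattern a \emph{clash} if their distance is at least $g/2$ but their images are within distance $2\rho$. If there is no clash, the map is injective and its image is $1$-tame. Let $U_j$ be gadget $j$, including its link to gadget $j+1$, and let $A_{jj'}$ be the event that there is a clash between $U_j$ and $U_{j'}$.

By (D) and stationarity, each vertex of the pattern has any given image with probability $O(1/n)$. If $j-j'\notin\{0,\pm1\}$, the images of $U_j$ and $U_{j'}$ are independent, so $\Pr(A_{jj'})=O(T^4\Delta^{2\rho}/n)=n^{-1+o(1)}$.

Now let $j-j'\in\{0,\pm1\}$. Consider first the clashes in which one vertex is $r$-deep on a link. Condition on everything outside that link. By Lemma~\ref{lem:deep}, such clashes have total probability $T^{O(1)}\Delta^{2\rho}2^{-r/2}=o(1)$. In any other clash, the two vertices are within $r$ steps of core vertices $w,w'$, whose images are within distance $3r$. If $w,w'$ lie on different core cycles, this has probability $O(\Delta^{3r}/n)$. If they lie on the same one, they are at least $g/3$ apart along it, so one of them is $\lfloor g/8\rfloor$-deep. Lemma~\ref{lem:deep}(2) then gives the bound $O(T^2\Delta^{3r}2^{-g/16})$. Altogether $\Pr(A_{jj'})=o(1)$.

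The event $A_{jj'}$ depends only on the random choices with indices $j,j+1,j',j'+1$. Since $m=n^{1-\Omega(1)}$, the events involving any given index have total probability $o(1)$. Lemma~\ref{lem:LLL} completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:extend}]
Let $M$ be a factor not containing $W$. Colour $W\setminus M$ red and $M\setminus W$ blue. At each port there are at least as many blue edges as red ones, so we can pair each red edge there with its own blue edge. At the ends of an edge of $W^+\setminus W$ the two numbers are equal, by Lemma~\ref{lem:skeleton}(2).

Starting from a red edge, follow the pairings in both directions, stopping on reaching a blue edge outside $W^+$. Either we obtain a closed alternating trail, or we obtain an alternating trail whose first edge $f'$ enters $W^+$, whose last edge $f$ leaves $W^+$, and whose other edges lie in $W^+$. In the second case $f\ne f'$, because an edge outside the $1$-tame graph $W^+$ cannot have both ends in it. Also $f,f'$ are in the same class. By Lemma~\ref{lem:clear} with $h=0$, some alternating bridge from $f$ to $f'$ repeats no internal vertex and has no internal vertex in $W^+$. This closes the trail.

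Switching on the closed trail gains some $j\ge1$ edges of $W$, loses none, and changes $O(j+T)$ edges. Repeat until $W\subseteq M$.
\end{proof}

\subsection{Random factors}

\begin{lem}\label{lem:marginal}
Let $F$ be tame, let $F_0\subseteq F$ be contained in a factor, and let $M$ be a uniformly random factor containing $F_0$. Let $e=xy$ be an edge outside $F$.
\begin{enumerate}
\item[(1)] Suppose that $F\cap B_{2s}(x)$ is a non-trivial route in $F_0$ ending at $x$, and that $e$ extends it. Then $\Pr(e\in M)-1/b$ is negligible.
\item[(2)] Suppose that some route $\Pi\subseteq B_{2s}(x)$ contains both $e$ and $F\cap B_{2s}(x)$. Then $\Pr(e\in M)\ge1/(3d)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Lambda_1,\Lambda_2,\Lambda_3$ be independent copies of $\Lambda$. Give a cycle of length $2j+2$ the weight
\[
\Pr(\Lambda_1+\Lambda_2+\Lambda_3=2j)\,\big(k(d-k)\big)^{-j}.
\]
Let $\kappa(M)$ be the total weight of the $M$-alternating cycles $C$ that contain $e$ and no edge of $F$. The map $(M,C)\mapsto(M\triangle C,C)$ is a weight-preserving involution which changes whether $e\in M$. Hence
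\begin{equation}\label{eq:switch}
\mathbb E\big[\kappa(M)\mathbf 1_{e\in M}\big]=\mathbb E\big[\kappa(M)\mathbf 1_{e\notin M}\big].
\end{equation}

Such a cycle consists of $e$ and an alternating path, which starts with an edge $f$ at $y$ and ends with an edge $f'$ at $x$. Here $f,f'$ are outside $F$, share ports with $e$, and lie in $M$ if and only if $e$ does not. The weight of the cycle is exactly the probability that three stages of the alternating walk from $f$ trace out this path. By Lemma~\ref{lem:mix}, each pair $(f,f')$ therefore contributes at most $(1+1/n)/|\Omega|$ to $\kappa(M)$.

In case (1), Lemma~\ref{lem:clear}, applied to $F+e$ with $h=0$, shows that each pair attains this bound up to a negligible relative error. If $e\in M$, there are $(d-k)^2$ pairs and $|\Omega|=(d-k)n$. If $e\notin M$, there are $k$ choices for $f$ and one for $f'$, and $|\Omega|=kn$. So, up to a negligible relative error, $\kappa(M)$ equals $(b-1)/n$ when $e\in M$ and $1/n$ otherwise. Now (1) follows from \eqref{eq:switch}.

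In case (2), we still have $\kappa(M)\le(1+o(1))(d-k)/n$ when $e\in M$. If $e\notin M$, each of the two ports of $e$ meets at most $k-1$ other edges of $\Pi$, so it meets an edge of $M$ outside $\Pi$. Take these as $f,f'$ and apply Lemma~\ref{lem:clear} to $F\cup\Pi$. This gives $\kappa(M)\ge(1-o(1))/(kn)$. By \eqref{eq:switch}, $\Pr(e\in M)\ge(1-o(1))/(1+k(d-k))\ge1/(3d)$.
\end{proof}

\begin{lem}\label{lem:target}
Let $F,F_0,M$ be as above. Fix $K=O(1)$, an edge $f$ with a direction, a vertex $y$, and $j\ge g/2$. With probability at least $1-2^{-g/5}$, the factor $M$ contains no $K$-tame route of length $j$ that starts with $f$, ends at $y$ and is vertex-disjoint from $F$.
\end{lem}

\begin{proof}
Condition on the first $j-\lfloor g/4\rfloor$ edges of such a route, and add them to $F_0$ and $F$. There is at most one way $\Gamma$ to complete the route, and we may assume that $\Gamma$ meets $F$ only in its first vertex. By (T), all but $o(g)$ vertices of $\Gamma$ are at distance more than $2s$ from $F$. Test the edges of $\Gamma$ in order. At each of these vertices, Lemma~\ref{lem:marginal}(1) shows that the next edge is in $M$ with conditional probability at most $1/2+o(1)$.
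\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:good}]
Choose a constant $K_0$ with $2^{-gK_0/10}\le n^{-2}$. We will take $K=3K_0$. A \emph{return at $v$} is a route in $M-V(W)$, of length between $g/2$ and $\ell$, with both ends in $B_{r+1}(v)$. If a route in $M-V(W)$ of length at most $\ell$ meets $B_r(v)$ or $B_\rho(v)$ in $j$ components, then by the girth it contains $\lfloor j/2\rfloor$ vertex-disjoint returns at $v$.

\medskip\noindent\emph{Step 1: a.a.s.\ no vertex has $K_0$ vertex-disjoint returns.}
Otherwise choose a vertex $v$ and $K_0$ disjoint returns at $v$ with the least possible total length. Their union is $(3K_0+1)$-tame. Indeed, if it had more components in some $B_\rho(w)$, it would contain $K_0+1$ disjoint returns at $w$, and omitting one would contradict minimality.

Given $v$, there are $O(\Delta^{2r}\ell)$ choices for the first edge, last vertex and length of each return. Reveal the returns one at a time, and apply Lemma~\ref{lem:target}, with $F$ consisting of $W^+$ and the earlier returns. The total probability is at most
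\[
n\big(O(\Delta^{2r}\ell)\,2^{-g/5}\big)^{K_0}\le n2^{-gK_0/10}=o(1).
\]
In particular, a.a.s.\ every route in $M-V(W)$ of length at most $\ell$ is $2K_0$-tame.

\medskip\noindent\emph{Step 2: (G1).}
Fix an edge with a direction, and suppose it lies in $M-V(W)$. Reveal the route $X$ of $M$ that starts with it, one edge at a time. Stop if it meets $W$, closes up, or ceases to be $2K_0$-tame. We claim that, from any point in this process, it stops within $4T$ further steps with conditional probability at least $\ell^{-2/3}$, as long as $X$ has length at most $\ell$. The probability of running for $\ell$ steps is then $\exp(-n^{\Omega(1)})$. A union bound over the first edge, together with Step 1, gives (G1).

To prove the claim, let $h=3s$ and $R=(h+1)s$, and write $F=W^+\cup X$. By (T), within $\rho$ steps the process either stops or reaches a vertex $x$ for which $F\cap B_R(x)$ is just the final part of $X$. Condition on the history at the first such time, and fix an edge $f$ extending $X$.

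All but $O(\ell\Delta^R+\Delta^g)=o(m)$ entrances $x'$ are at distance more than $R$ from $X$ and more than $g$ from $x$. For each of these, fix an edge $f'$ that extends its strand backwards from $x'$. By Lemmas~\ref{lem:mix} and \ref{lem:clear}, at least $b^{3T}/(4dn)$ routes $\Gamma$ of length $3T+1$ from $f$ to $f'$ satisfy all three conclusions of Lemma~\ref{lem:clear}.

Test the edges of such a route in order. Lemma~\ref{lem:marginal}(1) applies to all but the last $3s+1$ of them, and Lemma~\ref{lem:marginal}(2) applies to the rest. So $\Gamma\subseteq M$ with conditional probability at least $b^{-3T}n^{-o(1)}$. These events are disjoint for different $\Gamma$, and each of them stops the process. Their total probability is at least $n^{-o(1)}m/n\ge\ell^{-2/3}$, as claimed.

\medskip\noindent\emph{Step 3: (G2) and (G3).}
Assume the conclusions of Steps 1 and 2. A piece with $j\ge2$ components in $B_r(v)$ contains at least $j/3$ disjoint returns at $v$. A stray cycle meeting $B_r(v)$ contains at least one. This gives (G2), and shows that all pieces are tame.

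If (G3) fails at $v$, then $K_0$ of the stray cycles concerned avoid $B_r(v)$. For each of them, choose a \emph{connector}: a subpath of a piece, starting in $B_r(v)$ and ending within distance $r$ of that cycle. The connectors are disjoint from the chosen cycles, because their pieces meet $B_r(v)$.

There are $O(\Delta^r\ell)$ choices for the start, direction and length of each connector. Reveal the connectors; their union is tame. View each chosen cycle, with one edge removed, as a route starting within distance $r$ of the end of its connector. There are $O(\Delta^r\ell)$ choices for its first edge, last vertex and length. Applying Lemma~\ref{lem:target} to these routes in turn, the total probability is at most $n\big(O(\Delta^{2r}\ell^2)\,2^{-g/5}\big)^{K_0}=o(1)$.
\end{proof}

\subsection{Removing the stray cycles}

\begin{proof}[Proof of Lemma~\ref{lem:repair}]
Let $Z_1,\dots,Z_q$ be the stray cycles of $M$, and fix $v_i\in Z_i$. Every ball of radius $r$ has at least $2^r$ vertices and meets at most $K$ stray cycles, so $q\le Kn2^{-r}$. Let $s_0$ be a sufficiently large constant. By (G2), each piece meets each ball of radius $r$ in at most $K$ paths. A path in a tree has at most two vertices at any given distance from the root. So (B) gives:
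\begin{itemize}
\item[(H)] If an alternating walk is at $y$, and $u\le r$, then $u$ steps later it lies in a given piece, or in a special path at $y$, with conditional probability $O(K2^{-u/2})$.
\end{itemize}

\noindent\emph{Choosing starting edges.} For $i=1,\dots,q$ in turn, choose an edge $e_i$ among the $\lfloor\rho/2\rfloor$ edges following $v_i$ on $Z_i$, such that:
\begin{enumerate}
\item[(a)] $e_i$ is at distance more than $2s$ from $W^+$;
\item[(b)] $e_i$ is at distance more than $s_0$ from all special paths at $v_i$ that do not contain $v_i$;
\item[(c)] no piece is within distance $s_0$ of both $e_i$ and an earlier $e_j$.
\end{enumerate}
By (T) and (G2), conditions (a) and (b) exclude $O(s)$ candidates. By (G3), at most $K$ indices $j$ matter in (c). For each, $O(1)$ pieces are within distance $s_0$ of $e_j$. None of these is $Z_i$, by (b) for $e_j$, so each excludes $O(1)$ candidates. The choice is therefore possible.

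At each of the two ports of $e_i$, fix an edge outside $M$. Join these two edges by an alternating bridge, independently for each $i$. Together with $e_i$ this forms a closed alternating walk $C_i$. Let $A_i$ be the event that $C_i$ meets $W$, or that two of its steps along $M$ lie in the same piece. For $j\ne i$, let $A_{ij}$ be the event that $C_i$ and $C_j$ meet a common piece. We claim that
\begin{equation}\label{eq:small}
\Pr(A_i)+\sum_{j\ne i}\Pr(A_{ij})\le1/10\qquad\text{for all }i.
\end{equation}
By (D), at the cost of a constant factor, we may work with unconditioned alternating walks of $O(T)$ steps leaving the ends of the edges $e_i$.

\medskip\noindent\emph{The event $A_i$.} By (a) and Lemma~\ref{lem:clear}, applied to $W^++e_i$, the probability of meeting $W$ is negligible. Suppose that two positions $z,z'$ are in the same piece, although the walk between them uses an edge outside $M$. Say $z'$ is $a$ steps from $e_i$, and $z$ is at most $a$ steps from it.

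If $a\le r/2$, then $z,z'$ lie on different special paths at $v_i$, and one of these does not contain $v_i$. By (b), (B) and (G2), the probability of reaching such a path within $r/2$ steps is $O(K2^{-s_0/2})$.

If $a>r/2$, let $y$ be the position $\lfloor r/4\rfloor$ steps before $z'$. If $z$ lies between $y$ and $z'$, then $z'$ is on a special path at $y$. Otherwise we can expose the walks so that the piece of $z$ is known before leaving $y$. In both cases (H) applies, and the total probability is $O(T^22^{-r/8})=o(1)$.

\medskip\noindent\emph{The events $A_{ij}$.} We sum, over $j$, $a$ and $a'$, the probability that the position $a$ steps from $e_i$ and the position $a'$ steps from $e_j$ lie in the same piece. By (c), the terms with $a,a'\le s_0$ vanish. There are three other ranges.
\begin{itemize}
\item Let $s_0<\max(a,a')\le r/2$. By (G3) at $v_i$, only $K$ indices $j$ are possible. Condition on the walk with fewer steps and apply (H) to the other. The contribution is $O\big(K^2\sum_{u>s_0}u2^{-u/2}\big)$.
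\item Let $a>r/2\ge a'$. Condition on the walk from $e_i$ up to its position $y$ after $a-\lfloor r/2\rfloor$ steps. By (G3) at $y$, only $K$ indices $j$ are possible. For each, condition on the walk from $e_j$ and apply (H). The contribution is $O(T^22^{-r/4})$.
\item Let $a'>r/2$. For any vertex $z$, consider the sum over $j$ of the probability that the walk from $e_j$ is at $z$ after $a'$ steps. Reversing the walks, this is at most a constant times the probability that an alternating walk from a suitable edge at $z$ is at an end of some $e_j$ after $a'$ steps. A ball of radius $r$ contains at most $2K$ such ends, so by (B) the sum is $O(2^{-r/4})$. By (G1), the contribution is $O(T^2\ell2^{-r/4})=o(1)$.
\end{itemize}
This proves \eqref{eq:small} when $s_0$ is large enough.

By Lemma~\ref{lem:LLL}, we can choose the $C_i$ so that they avoid $W$ and all their steps along $M$ lie in distinct pieces. In particular they are vertex-disjoint cycles. Switch on all of them. This changes $O(qT)$ edges and preserves $W$. A piece that was a path loses at most one edge, so each of its parts is still attached to $W$. Each $Z_i$ loses only $e_i$, and becomes attached to a part of a piece that was a path. So every cycle of the new factor meets $W$.
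\end{proof}

\appendix
\section{Proof of Lemma \ref{lem:mix}}

Let $A$ be the adjacency matrix of $G$. Both $A$ and $A^{\mathsf T}$ have norm at most $(1-\gamma)d$ on functions of mean zero. If a doubly stochastic matrix of order $O(n)$ has norm at most $1-\Omega(1)$ on such functions, then a power of it with exponent $O(\log n)$ is entrywise within $n^{-4}$ of uniform. Applied to $A/d$ and $A^{\mathsf T}/d$, this settles the route walk in a digraph.

\medskip\noindent\emph{The zigzag walk.} This is the usual non-backtracking walk on the ports (compare \cite{ABLS}). Identify the states with the $dn$ pairs $(u,v)$ such that $A_{uv}=1$. Let $P_1,P_2$ be the orthogonal projections onto the functions of the first and of the second coordinate. On functions of mean zero, $\|P_2P_1\|\le1-\gamma$. Two steps of the walk have transition operator $R_2R_1$ or its adjoint, where $R_i=P_i-(I-P_i)/(d-1)$. As $d\ge3$,
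\[
\|R_i\phi\|^2\le\|\phi\|^2-\tfrac34\|(I-P_i)\phi\|^2 .
\]
Suppose $\phi$ is a unit vector of mean zero with $\|R_2R_1\phi\|\ge1-\eta$. Then $\phi$, $P_1\phi$, $R_1\phi$ and $P_2R_1\phi$ are all within $O(\sqrt\eta)$ of one another. So $\|P_2P_1\phi\|\ge1-O(\sqrt\eta)$, which forces $\eta=\Omega(1)$.

\medskip\noindent\emph{The alternating walk.} Two steps give a doubly stochastic matrix $Q$ on a set of $n$ ports: all ports in a graph, or those on one side in a digraph. For a port $y$ on the other side (any port, in a graph), let $M(y)$ and $N(y)$ be its neighbours along edges in $M$ and outside $M$. Then
\[
\langle\phi,(I-Q)\phi\rangle=\frac1{2k(d-k)}\sum_y\ \sum_{x\in M(y),\,x'\in N(y)}\big(\phi(x)-\phi(x')\big)^2 .
\]
Both $M(y)$ and $N(y)$ are non-empty. By the triangle inequality, the inner sum is therefore at least a positive constant times the same sum over all ordered pairs of neighbours of $y$. Summed over $y$, the latter equals $2(d^2\|\phi\|^2-\|A\phi\|^2)$, or the same expression with $A^{\mathsf T}$. For $\phi$ of mean zero this is at least $2\gamma d^2\|\phi\|^2$. Hence $(I+Q)/2$ has norm at most $1-\Omega(1)$ on such functions, uniformly in $M$.

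Take $T$ to be a multiple of $4$ and a sufficiently large constant times $\log n$. Let $J$ be binomial with parameters $T/2-1$ and $1/2$. Then $\mathbb E\,Q^J=((I+Q)/2)^{T/2-1}$ is entrywise within $n^{-4}$ of uniform, and $\Pr(J<T/8)\le n^{-4}$. Two more steps turn a nearly uniform port into a nearly uniform state. So we may take $\Lambda=2J+2$, with $J$ conditioned to be at least $T/8$. \qed

\end{document}
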